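\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{Periodic Groups with Polynomial Dehn Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

We construct an infinite finitely presented periodic group whose Dehn function is bounded above by a polynomial. Moreover, for any $\varepsilon>0$, the group may be chosen so that every element of length $n$ has order $O(n^\varepsilon)$. The construction uses neither $S$-machines nor nil algebras: the group is an amalgam of finite groups which, modulo a finite normal subgroup, is isomorphic to its own wreath product with a finite group.

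\section{Introduction}

Let $\langle S\mid\mathcal{R}\rangle$ be a finite presentation of a group $G$. The \textit{area} of a word $w$ representing $1$ in $G$ is the least number of conjugates of elements of $\mathcal{R}^{\pm1}$ whose product is freely equal to $w$. Equivalently, it is the least number of cells in a van Kampen diagram with boundary label $w$ (see [8]). The \textit{Dehn function} $\delta(n)$ is the largest area of such a word of length at most $n$. Whether $\delta$ is bounded by a polynomial does not depend on the finite presentation. When it is, the word problem of $G$ belongs to NP (see [1]).

A group is \textit{periodic}, or \textit{torsion}, if each of its elements has finite order. The first finitely generated infinite periodic groups were found by Golod [4], and the first of bounded exponent by Novikov and Adian [12]. No such group lies in a hyperbolic group [3], while any finitely presented group with subquadratic Dehn function is hyperbolic [6], [13]. This raises the question of how much torsion is compatible with a small Dehn function.

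For \textit{subgroups}, the answer is known. Ol'shanskii and Sapir [14] embedded the free Burnside groups of large odd exponent into groups with Dehn function at most $n^{10}$, and Wagner [19] lowered the bound to the optimal $n^2$. General embedding theorems with control of the Dehn function appear in [1], [2], and [20]. In all of these constructions the ambient group is built from an $S$-machine and has elements of infinite order. The same is true of the finitely presented torsion-by-cyclic groups of [15].

Whether the \textit{whole} of an infinite finitely presented group can be periodic was settled only in 2026, by OpenAI [16]; see also [17]. That example is a Steinberg group over a finitely presented algebra with a matrix-nil augmentation ideal. To our knowledge, no polynomial bound is known for its Dehn function. This leaves the following question:

\begin{center}
Can an infinite periodic group satisfy a polynomial isoperimetric inequality?
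\end{center}

We prove that it can.

\begin{theorem}\label{main}
There exists an infinite finitely presented periodic group whose Dehn function is bounded above by a polynomial.
\end{theorem}

The orders of the elements can be controlled at the same time.

\begin{theorem}\label{orders}
For every $\varepsilon>0$, the group of Theorem \ref{main} can be chosen so that, for some constant $C$ and all $n\geq1$, every element of length at most $n$ has order at most $Cn^\varepsilon$.
\end{theorem}

Mihailova's fiber product construction turns Theorem \ref{main} into a statement about free groups.

\begin{corollary}\label{fiber}
There is a finitely generated free group $L$ such that $L\times L$ has a finitely generated subgroup of infinite index which is at most polynomially distorted and contains a positive power of every element of $L\times L$.
\end{corollary}

By the results quoted above, the Dehn function in Theorem \ref{main} is at least quadratic. We do not reach this lower bound. The degree given by our proof is large and depends on $\varepsilon$, and it remains open whether an infinite periodic group can have quadratic Dehn function.

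The proof is independent of [16]. We define a group $\Gamma$ generated by copies of the alternating group $\mathrm{Alt}(5)$, called \textit{letters}. The defining relations are the multiplication tables of the finite groups generated by certain sets of letters, called \textit{packets}. The construction is arranged to have three properties:

\begin{enumerate}
\item[(a)] $\Gamma$ maps to a wreath product $\Gamma\wr T$, where $T$ is a finite group of exponent $30$ (Lemma \ref{psi});
\item[(b)] every defining relator occurs as a coordinate of the image of a defining relator (Lemma \ref{parent}), which forces this map to have finite kernel (Lemma \ref{kernel});
\item[(c)] the coordinates of the image of a long element are shorter than that element by a prescribed large factor (Lemma \ref{contraction}).
\end{enumerate}

Periodicity and the area bound then both follow by induction on length.

Several ingredients are classical. Proving periodicity by contraction in a wreath recursion is due to Grigorchuk [5]; see [10] for the general theory. P. M. Neumann [11] constructed a finitely generated perfect group $G$ isomorphic to $G\wr\mathrm{Alt}(6)$, and the use of commutators in a perfect group to isolate coordinates is standard in that setting. Deriving many commutation relations from a few by moving to general position is familiar from presentations of Steinberg groups [7]. Finally, [16] also relies on a finite presentation that contains a description of itself, though there it takes the form of a self-simulating rewriting system. The main point of the present construction is (b), which makes it unnecessary to add new relations at each level of the recursion.

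Section 2 collects general facts. The letters and packets are defined in Section 3, and the structure of $\Gamma$ is determined in Section 4. Section 5 treats the orders of elements, Section 6 the Dehn function, and Section 7 the corollary.

\section{Preliminaries}

\subsection{Wreath recursions}

Let $T$ be a finite group, and let $X$ denote the set $T$ with $T$ acting by left multiplication. For a group $H$, an element $h$ of the wreath product $H\wr T$ consists of an element $\pi(h)\in T$ and a family of \textit{sections} $h|_x\in H$, $x\in X$. Multiplication is given by
\begin{equation}\label{product}
\pi(gh)=\pi(g)\pi(h),\qquad (gh)|_x=g|_{\pi(h)x}\,h|_x .
\end{equation}
We identify $T$ with the subgroup of elements whose sections are all trivial. For $g\in H$, let $[g]_x$ be the element with trivial image in $T$, section $g$ at $x$, and trivial sections elsewhere. Then
$$h=\pi(h)\prod_{x\in X}[h|_x]_x,\qquad t[g]_xt^{-1}=[g]_{tx}.$$

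Given a homomorphism $\Psi:F\to F\wr T$, we write $\pi(w)$ and $w|_x$ for the corresponding data of $\Psi(w)$. The group $F$ acts on the set of finite strings over $X$ by the rule $w(xv)=(\pi(w)x)\,(w|_x)(v)$. Let $N$ be the kernel of this action. Two facts follow by induction on the length of a string:

\begin{enumerate}
\item[(N1)] $w\in N$ if and only if $\pi(w)=1$ and every section of $w$ lies in $N$;
\item[(N2)] if $\pi(w)=1$ and every section of $w$ lies in $N\cup\{w\}$, then $w\in N$.
\end{enumerate}

\subsection{Perfect groups}

For a group $A$, an element $a\in A$, and a subset $U\subseteq X$, let $a^U\in A^X$ be the function equal to $a$ on $U$ and to $1$ elsewhere.

\begin{lemma}\label{selectors}
Let $A$ be perfect, and let $\cU$ be a family of subsets of $X$ such that every singleton is an intersection of members of $\cU$. Then the elements $a^U$, with $a\in A$ and $U\in\cU$, generate $A^X$.
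\end{lemma}

\begin{proof}
We have $[a^U,a'^{\,V}]=[a,a']^{U\cap V}$. As $A$ is perfect, the family of sets $U$ for which the generated subgroup contains all $a^U$ is closed under intersection. So it contains the singletons.
\end{proof}

We use two facts about central extensions. The first is due to Schur and may be found in Chapters 10 and 11 of [18].

\begin{lemma}\label{schur}
Let $E$ be a perfect group with a central subgroup $C$ of finite index. Then $E$ is finite, and $C$ is a quotient of the Schur multiplier of $E/C$.
\end{lemma}

The second is needed only for Theorem \ref{orders}.

\begin{lemma}[Moravec {[9]}]\label{moravec}
The exponent of the Schur multiplier of a finite group is bounded in terms of the exponent of that group.
\end{lemma}

\subsection{Finite kernels and area}

It is well known that a finite kernel does not affect the Dehn function. Since we apply this inside a recursion, we need a version for individual words.

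\begin{lemma}\label{finite kernel}
Let $\psi:\Gamma\to\Gamma'$ be an epimorphism with finite kernel $Z$, where $\Gamma=\langle S\mid\mathcal{R}\rangle$ and $\Gamma'=\langle S'\mid\mathcal{R}'\rangle$ are finite presentations. For each $s\in S$, fix a word $w_s$ over $S'$ representing $\psi(s)$. Then there is a constant $C$ with the following property. If $w$ is a word of length $n$ representing $1$ in $\Gamma$, and $w'$ is obtained from $w$ by substituting $w_s$ for each $s$, then
$$\Area_\Gamma(w)\leq C\,(\Area_{\Gamma'}(w')+n).$$
\end{lemma}

\begin{proof}
Let $\Delta$ be a van Kampen diagram of minimal area for $w'$. Each vertex $v$ of $\Delta$ determines an element of $\Gamma'$, namely the label of any path from the base vertex to $v$. Choose a preimage $\tilde v\in\Gamma$ of this element, taking $1$ at the base vertex.

Orient each edge of $\Delta$. For an edge from $u$ to $v$, the element $\tilde u^{-1}\tilde v$ lies in the finite set $\psi^{-1}(S'^{\pm1})$. Relabel the edge by a shortest word over $S$ representing this element. The boundary label of each cell becomes a word of bounded length that represents $1$ in $\Gamma$, and so has bounded area. Hence the new boundary label $\tilde w$ of $\Delta$ has area $O(\Area_{\Gamma'}(w'))$.

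Let $g_i\in\Gamma$ be the value of the prefix of $w$ of length $i$, and let $v_i$ be the vertex of $\Delta$ at the end of the corresponding prefix of $w'$. Then $g_i^{-1}\tilde v_i\in Z$ for all $i$, and this element is trivial for $i=0$ and $i=n$. So in the Cayley graph of $\Gamma$, the loops labelled by $w$ and $\tilde w$ are joined by a ladder of $n$ loops of bounded length. These contribute $O(n)$ to the area.
\end{proof}

\section{Letters and packets}

\subsection{Parameters}

Let $A=\mathrm{Alt}(5)$, a perfect group of order $60$ and exponent $30$. Fix an integer $\kappa\geq2$ and set $b=30\kappa$. A further integer $m$, large in terms of $b$, is chosen in Section 3.3.

Let $T=A^{3m}$, and let $X$ be the set $T$ as in Section 2.1. We denote the coordinates of a point $x\in X$ by $x_1,\dots,x_{3m}$. We also group them into three blocks, writing $x=(x^0,x^1,x^2)$ with $x^i\in A^m$.

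The \textit{distance} $d$ between two points of $X$, or of $A^m$, is the number of coordinates in which they differ. A subset is \textit{connected} if any two of its points are joined by a path in the subset whose consecutive points are at distance $1$.

Let $\cU$ consist of $X$ and the sets $\{x:x_c=a\}$ for $1\leq c\leq3m$ and $a\in A$. This family satisfies the hypothesis of Lemma \ref{selectors}. Set
$$\ell=|\cU|=180m+1,\qquad k=2\ell,\qquad J=\{1,\dots,k\}.$$

\subsection{The letters}

Define the set of \textit{slots} to be
$$\Sigma=J\ \sqcup\ (J\times\cU)\ \sqcup\ \{q_1,q_2\},$$
where $q_1,q_2$ are two further symbols. The \textit{letters} are the following symbols:

\begin{itemize}
\item $M_c$, for $1\leq c\leq3m$;
\item $P(\sigma,U)$, for $\sigma\in\Sigma$ and $U\in\cU$;
\item $D(j,U)$, for $j\in J$ and $U\in\cU$.
\end{itemize}

The letters $M_c$ are called \textit{movers}, and all others are called \textit{passive}. Put
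$$\cP_\sigma=\{P(\sigma,U):U\in\cU\},\qquad \cD=\{D(j,U):j\in J,\ U\in\cU\}.$$

The \textit{small packets} are the following sets of letters:

\begin{enumerate}
\item[(1)] every set of one or two letters;
\item[(2)] $\cP_\sigma\cup\{M_c\}$, for all $\sigma$ and $c$;
\item[(3)] $\cP_\sigma\cup\cP_{\sigma'}$, for all $\sigma,\sigma'$, possibly equal;
\item[(4)] $\{D(j,U),\,P(j,U),\,P((j,U),X)\}$, for all $j$ and $U$.
\end{enumerate}

A \textit{packet} is a small packet or the set $\cD$. Every packet contains at most two movers. Every small packet $\rho$ has at most $k$ letters, so we may list its letters as $\rho(1),\dots,\rho(k)$, with repetitions allowed.

Let $F$ be the free product of copies of $A$, one for each letter. For a letter $g$ and $a\in A$, write $g(a)$ for the copy of $a$ in the factor corresponding to $g$. For a set of letters $\rho$, let $F_\rho\leq F$ be generated by the corresponding factors.

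\subsection{Addresses}

For fixed $b$, the number of packets is bounded by a polynomial in $m$, and the size of a ball of radius $r$ in $A^m$ is a polynomial in $m$ of degree $r$. Meanwhile $|A^m|=60^m$. So, choosing points greedily, we may take $m\geq4b+2$ large enough that:

\begin{itemize}
\item each packet $\rho$ can be assigned an \textit{address} $c_\rho\in A^m$, with $d(c_\rho,c_{\rho'})\geq8b+3$ whenever $\rho\neq\rho'$;
\item a ball of radius $4b+1$ in $A^m$ is more than twice as large as a ball of radius $4b$.
\end{itemize}

For a letter $g$, write $c_g$ for the address of the packet $\{g\}$, and set
$$W_g=\{y\in A^m:\ d(y,c_\rho)>4b\text{ for every packet $\rho$ not containing $g$}\}.$$

\begin{lemma}\label{geometry} \
\begin{enumerate}
\item[(a)] $W_g$ is connected and contains $c_\rho$ for every packet $\rho$ containing $g$.
\item[(b)] For all $y,y'\in A^m$, there exists $t\in A^m$ such that $ty$ and $ty'$ lie in $W_g$ for every letter $g$.
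\end{enumerate}
\end{lemma}

\begin{proof}
(a) The second assertion follows from the separation of the addresses. For the first, let $c$ be an address, and consider the shell of points at distance $4b+1$ or $4b+2$ from $c$. It is at distance greater than $4b$ from every address, and so lies in $W_g$.

The shell is connected. Indeed, the value in a coordinate where a point differs from $c$ can be changed to any other value differing from that of $c$. Also, for a point at distance $4b+1$, one such coordinate can be exchanged for a new one by first adding the new one and then removing the old.

So, given a path in $A^m$ between two points of $W_g$, each passage through one of the excluded balls can be replaced by a path in the surrounding shell.

(b) The balls of radius $4b+1$ about the addresses are disjoint. Hence the union of the balls of radius $4b$ contains fewer than half of the points of $A^m$. So fewer than half of all $t$ carry $y$ into this union, and likewise for $y'$.
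\end{proof}

\subsection{The recursion}

To each slot $\sigma$ we assign a partial function $\gamma_\sigma$ from $X$ to the set of letters. Its value $\gamma_\sigma(x)$, when defined, is called the \textit{content} of $\sigma$ at $x$. The definition is:
\begin{align*}
\gamma_j(x)&=\rho(j) &&\text{if $x^0=c_\rho$ for a small packet $\rho$} &&(j\in J),\\
\gamma_{(j,U)}(x)&=D(j,U) &&\text{if $x^0=c_{\cD}$} &&(j\in J,\ U\in\cU),\\
\gamma_{q_i}(x)&=g &&\text{if $x^i=c_g$ and $x^0\in W_g$} &&(i=1,2).
\end{align*}
Let $X_\sigma$ be the domain of $\gamma_\sigma$.

Passive letters are given contents as follows.

\begin{itemize}
\item The letter $P(\sigma,U)$ has content $\gamma_\sigma(x)$ at each $x\in X_\sigma\cap U$, and has no content elsewhere.
\item The letter $D(j,U)$ has content $D(j,U)$ at each $x$ with $x^0=c_{\cD}$. At every other point it agrees with $P(j,U)$.
\end{itemize}

Now define $\Psi:F\to F\wr T$ on the free factors. The image of $M_c(a)$ is the element of $T$ with $a$ in the $c$-th coordinate and $1$ elsewhere. For a passive letter $g$, set $\pi(g(a))=1$ and
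$$g(a)|_x=\begin{cases}h(a)&\text{if $g$ has content $h$ at $x$,}\\ 1&\text{if $g$ has no content at $x$.}\end{cases}$$
Note that
\begin{equation}\label{D}
\Psi\big(D(j,U)(a)\big)=\Psi\big(P(j,U)(a)\big)\,\Psi\big(P((j,U),X)(a)\big).
\end{equation}
As in Section 2.1, let $N$ be the kernel of the resulting action of $F$ on strings. For each packet $\rho$, set $G_\rho=F_\rho/(N\cap F_\rho)$.

\begin{lemma}\label{local}
Let $B\subseteq X$ be a ball of radius $2b$.
\begin{enumerate}
\item[(a)] Each slot, and each passive letter, has at most one letter as its content on $B$.
\item[(b)] There is a packet containing all contents of all passive letters at all points of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be the center of $B$. For each $i$, at most one address lies within distance $2b$ of $x^i$. A content of a given slot or passive letter is determined by the address appearing in one fixed block, so (a) follows.

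For (b), suppose first that $d(x^0,c_\rho)\leq2b$ for some packet $\rho$. On $B$, the contents of the slots in $J\sqcup(J\times\cU)$ and of the letters in $\cD$ then belong to $\rho$. If $q_i$ has content $g$ at $y\in B$, then $y^0\in W_g$ while $d(y^0,c_\rho)\leq4b$. So $g\in\rho$ as well.

If there is no such $\rho$, then only the slots $q_1$ and $q_2$ can have contents on $B$. By (a), these contents lie in a packet of type (1).
\end{proof}

\begin{lemma}\label{sections}
Let $\rho$ be a packet, $w\in F_\rho$, and $x\in X$. Then $d(x,\pi(w)x)\leq2$, and $w|_x$ is a product of elements $h(a)$, where each $h$ is a content of a letter of $\rho$ at a point within distance $2$ of $x$. In particular, $w|_x\in F_{\rho'}$ for some packet $\rho'$.
\end{lemma}

\begin{proof}
As $\rho$ has at most two movers, $\pi(F_\rho)$ changes at most two fixed coordinates. Apply (\ref{product}) and Lemma \ref{local}(b).
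\end{proof}

\begin{lemma}\label{finite}
For every packet $\rho$, the group $G_\rho$ is finite of exponent dividing $900$.
\end{lemma}

\begin{proof}
By (N1), the class of $w$ modulo $N$ is determined by $\pi(w)$ and the classes of its sections. We proceed in five steps.

\textbf{1.} If $\rho$ consists of movers, then $G_\rho$ is a subgroup of $T$.

\textbf{2.} Suppose $\rho$ consists of one mover together with either one passive letter or a set $\cP_\sigma$. By Lemmas \ref{sections} and \ref{local}(a), for each $x$ the sections $w|_x$ of all $w\in F_\rho$ lie in a single free factor of $F$. So $G_\rho$ is finite. Further, $\pi(w^{30})=1$ and the sections of $w^{30}$ lie in copies of $A$, so that $w^{900}\in N$.

\textbf{3.} Suppose $\rho$ consists of one or two passive letters. On a subgroup generated by passive letters, taking the section at a point is a homomorphism, and it carries each factor identically onto a factor or kills it. Starting from $F_\rho$, take sections repeatedly along a string, and stop the first time that the image involves a mover.

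Let $\Phi$ be the set of homomorphisms $F_\rho\to F$ obtained at the moment of stopping, over all strings. Each is determined by what it does to the letters of $\rho$, so $\Phi$ is finite. Before the moment of stopping, no entry of the string is changed by $F_\rho$. Hence $w\in N$ if and only if $\varphi(w)\in N$ for all $\varphi\in\Phi$.

The image of each $\varphi\in\Phi$ involves at most two letters, at least one of which is a mover. So $G_\rho$ embeds in a finite product of groups treated in Steps 1 and 2.

\textbf{4.} If $\rho$ has type (3) or (4), then its letters are passive and have at most two different contents at each point. So $G_\rho$ embeds in a finite product of groups treated in Steps 1--3.

\textbf{5.} Let $\rho=\cD$. If $x^0=c_{\cD}$, then $w|_x=w$ for all $w\in F_{\cD}$. At any other point, taking the section is a homomorphism from $F_{\cD}$ to $F_{\rho'}$ for a small packet $\rho'$. By (N1) and (N2), $w\in N$ if and only if all of the latter sections lie in $N$. So $G_{\cD}$ embeds in a finite product of groups treated in Steps 1--4.
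\end{proof}

\section{The group $\Gamma$}

\subsection{Definition}

Call an element of $F$ a \textit{relator} if it lies in $N\cap F_\rho$ for some packet $\rho$. Let $\Gamma$ be the quotient of $F$ by the normal closure of all relators.

By Lemma \ref{finite}, $N\cap F_\rho$ has finite index in the finitely generated group $F_\rho$, and so is finitely generated. As $F$ is finitely presented and there are finitely many packets, \textit{$\Gamma$ is finitely presented}.

The image $\Gamma_\rho$ of $F_\rho$ in $\Gamma$ is isomorphic to $G_\rho$. We make repeated use of the following consequence of the definition:

\begin{enumerate}
\item[$(*)$] If $u,v\in F_\rho$ for some packet $\rho$ and $\Psi(u)=\Psi(v)$, then $u=v$ in $\Gamma$.
\end{enumerate}

\begin{lemma}\label{psi}
The homomorphism $\Psi$ induces a homomorphism $\psi:\Gamma\to\Gamma\wr T$.
\end{lemma}

\begin{proof}
If $r$ is a relator, then $\pi(r)=1$. By (N1) and Lemma \ref{sections}, every section of $r$ is a relator.
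\end{proof}

By $(*)$, the factors corresponding to distinct movers commute in $\Gamma$. So they generate a quotient of $T$, which $\psi$ maps onto $T$. We may therefore identify this subgroup of $\Gamma$ with $T$. In particular, the points of $X=T$ may be regarded as elements of $\Gamma$.

\subsection{Atoms}

We now begin to construct an approximate inverse of $\psi$.

Fix a slot $\sigma$. The assignment $P(\sigma,U)(a)\mapsto a^U$ defines a homomorphism $F_{\cP_\sigma}\to A^X$, which is surjective by Lemma \ref{selectors}. For $x\in X_\sigma$ and $a\in A$, choose a preimage $u_{\sigma,x}(a)$ of $a^{\{x\}}$. Then
\begin{equation}\label{atom}
\Psi(u_{\sigma,x}(a))=[g(a)]_x,\qquad\text{where } g=\gamma_\sigma(x).
\end{equation}
Let $\alpha_{\sigma,x}(a)$ be the image of $u_{\sigma,x}(a)$ in $\Gamma$.

\begin{lemma}\label{atoms}
Each $\alpha_{\sigma,x}:A\to\Gamma$ is a homomorphism. Moreover:
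\begin{enumerate}
\item[(a)] $P(\sigma,U)(a)=\prod_{x\in X_\sigma\cap U}\alpha_{\sigma,x}(a)$ in $\Gamma$;
\item[(b)] if $x\neq y$, then the images of $\alpha_{\sigma,x}$ and $\alpha_{\sigma',y}$ commute;
\item[(c)] if $\gamma_\sigma(x)=\gamma_{\sigma'}(x)$, then $\alpha_{\sigma,x}=\alpha_{\sigma',x}$;
\item[(d)] if $t\in T$ has one nontrivial coordinate and $\gamma_\sigma(x)=\gamma_\sigma(tx)$, then $t\,\alpha_{\sigma,x}(a)\,t^{-1}=\alpha_{\sigma,tx}(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each assertion is an equality between two words in the letters of one packet: a packet of type (2) for (d), and of type (3) otherwise. By (\ref{atom}), the two words have the same image under $\Psi$. So $(*)$ applies.
\end{proof}

For $x\in X_\sigma$, define the homomorphism $\beta_{\sigma,x}:A\to\Gamma$ by $\beta_{\sigma,x}(a)=x^{-1}\alpha_{\sigma,x}(a)\,x$.

\begin{lemma}\label{linking}
The homomorphism $\beta_{\sigma,x}$ depends only on the letter $g=\gamma_\sigma(x)$.
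\end{lemma}

\begin{proof}
By Lemma \ref{atoms}(d), $\beta_{\sigma,x}$ is constant as $x$ ranges over a connected set on which $\gamma_\sigma$ is constant. By Lemma \ref{atoms}(c), it is unchanged when $\sigma$ is replaced with another slot having the same content at $x$.

The sets on which $q_1$ and $q_2$ have content $g$ are
$$Y_1=W_g\times\{c_g\}\times A^m,\qquad Y_2=W_g\times A^m\times\{c_g\}.$$
By Lemma \ref{geometry}(a), these sets are connected and have a common point. So all $\beta_{q_i,x}$ with $x\in Y_i$, $i=1,2$, are equal.

If any other slot $\sigma$ has content $g$ at $x$, then $x^0=c_\rho$ for a packet $\rho$ containing $g$. In this case $\sigma$ has content $g$ on the whole connected set $\{c_\rho\}\times A^m\times A^m$. This set meets $Y_1$, since $c_\rho\in W_g$.
\end{proof}

Every letter $g$ occurs as a content of $q_1$. So, denoting the homomorphism of Lemma \ref{linking} by $\beta_g$, we may define for each $x\in X$ a homomorphism
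$$\lambda_x:F\to\Gamma,\qquad \lambda_x(g(a))=x\,\beta_g(a)\,x^{-1}.$$
By construction,
\begin{equation}\label{lambda}
t\lambda_x(w)t^{-1}=\lambda_{tx}(w),\qquad \lambda_x(g(a))=\alpha_{\sigma,x}(a)\ \text{ whenever }\gamma_\sigma(x)=g.
\end{equation}
From (\ref{atom}) and (\ref{lambda}), we also obtain
\begin{equation}\label{psi lambda}
\psi(\lambda_x(w))=[w]_x\quad\text{in }\Gamma\wr T.
\end{equation}
Set $K_x=\lambda_x(F)$.

\begin{lemma}\label{commute}
If $x\neq y$, then $K_x$ and $K_y$ commute elementwise.
\end{lemma}

\begin{proof}
Let $g$ and $h$ be letters. Choose $t=(t^0,t^1,t^2)\in T$ with $t^1x^1=c_g$ and $t^2y^2=c_h$. By Lemma \ref{geometry}(b), we may choose $t^0$ so that $t^0x^0\in W_g$ and $t^0y^0\in W_h$. Then $\gamma_{q_1}(tx)=g$ and $\gamma_{q_2}(ty)=h$.

By (\ref{lambda}), conjugation by $t$ carries $\lambda_x(g(a))$ to $\alpha_{q_1,tx}(a)$ and $\lambda_y(h(a'))$ to $\alpha_{q_2,ty}(a')$. These commute by Lemma \ref{atoms}(b).
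\end{proof}

By Lemma \ref{commute} and (\ref{lambda}), there is a homomorphism $\Lambda:F\wr T\to\Gamma$ which is the identity on $T$ and sends $[w]_x$ to $\lambda_x(w)$.

\begin{lemma}\label{decomposition}
The composition $\Lambda\Psi$ is the quotient map $F\to\Gamma$. In other words, for all $w\in F$,
$$w=\pi(w)\prod_{x\in X}\lambda_x(w|_x)\quad\text{in }\Gamma.$$
\end{lemma}

\begin{proof}
It suffices to check this on the free factors. It is clear for movers. For $P(\sigma,U)$, it follows from Lemma \ref{atoms}(a) and (\ref{lambda}). Finally, (\ref{D}) and $(*)$, applied to a packet of type (4), show that $D(j,U)(a)=P(j,U)(a)\,P((j,U),X)(a)$ in $\Gamma$. So the statement for $D(j,U)$ follows from the previous case.
\end{proof}

\subsection{The kernel of $\psi$}

The next statement is the reason for introducing the letters of $\cD$.

\begin{lemma}\label{parent}
For every relator $r$, there exist a relator $\hat r$ and a point $x\in X$ such that $\hat r|_x=r$.
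\end{lemma}

\begin{proof}
If $r\in F_{\cD}$, then take $\hat r=r$ and any $x$ with $x^0=c_{\cD}$.

Otherwise, $r\in N\cap F_\rho$ for a small packet $\rho$, so that we may write
$$r=\rho(j_1)(a_1)\cdots\rho(j_n)(a_n)$$
with $j_i\in J$ and $a_i\in A$. Fix $x$ with $x^0=c_\rho$. Let $\bar u_j(a)\in F_{\cD}$ be obtained from $u_{j,x}(a)$ by replacing each letter $P(j,U)$ with $D(j,U)$, and set
$$\hat r=\bar u_{j_1}(a_1)\cdots\bar u_{j_n}(a_n)\in F_{\cD}.$$

At points $y$ with $y^0\neq c_{\cD}$, the letters $D(j,U)$ and $P(j,U)$ have the same contents. So (\ref{atom}) implies that $\hat r|_x=r$, and that $\hat r|_y=1$ at every other such point. At points $y$ with $y^0=c_{\cD}$, we have $\hat r|_y=\hat r$.

Since $\pi(\hat r)=1$ and $r\in N$, (N2) implies that $\hat r\in N$. Hence $\hat r$ is a relator.
\end{proof}

\begin{lemma}\label{kernel}
The homomorphism $\psi:\Gamma\to\Gamma\wr T$ is surjective, and its kernel $Z$ is finite and abelian. Moreover, the exponent of $Z$ divides an integer $e$ that does not depend on $\kappa$ or $m$.
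\end{lemma}

\begin{proof}
Surjectivity follows from (\ref{psi lambda}).

Let $r$ be a relator, and let $\hat r$ and $x$ be given by Lemma \ref{parent}. Applying Lemma \ref{decomposition} to $\hat r$ yields
$$\lambda_x(r)\prod_{y\neq x}\lambda_y(\hat r|_y)=1.$$
So, by Lemma \ref{commute}, $\lambda_x(r)$ is central in $K_x$. Conjugating by $T$, the same holds for every $x\in X$.

Fix $x$ and a packet $\rho$. The group $\lambda_x(F_\rho)$ is generated by images of $A$, and so is perfect. Its subgroup $\lambda_x(N\cap F_\rho)$ is central, and the quotient by this subgroup is a quotient of $G_\rho$. By Lemmas \ref{finite} and \ref{schur}, $\lambda_x(N\cap F_\rho)$ is therefore finite. It is also a quotient of the Schur multiplier of a finite group of exponent dividing $900$. By Lemma \ref{moravec}, its exponent divides an absolute constant $e$.

Let $Z$ be generated by the finitely many subgroups $\lambda_x(N\cap F_\rho)$. Each of them is centralized by every $K_y$, and they are permuted by $T$. By Lemma \ref{decomposition}, $\Gamma$ is generated by $T$ and the subgroups $K_y$. Hence $Z$ is a finite abelian normal subgroup of $\Gamma$, of exponent dividing $e$.

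It remains to see that $Z=\ker\psi$. By (\ref{psi lambda}), $\psi(Z)=1$. Conversely, each $\lambda_x$ maps every relator into $Z$, so $\Lambda$ induces a homomorphism $\bar\Lambda:\Gamma\wr T\to\Gamma/Z$. By Lemma \ref{decomposition}, $\bar\Lambda\psi$ is the quotient map $\Gamma\to\Gamma/Z$. Thus $\ker\psi\leq Z$.
\end{proof}

\begin{corollary}\label{infinite}
The group $\Gamma$ is infinite.
\end{corollary}

\begin{proof}
It maps onto $\Gamma\wr T$, which is larger than $\Gamma$ if $\Gamma$ is finite.
\end{proof}

\section{Contraction and the orders of elements}

Let $S$ be the union of the subgroups $\Gamma_\rho$ over all packets $\rho$. This is a finite symmetric generating set of $\Gamma$ containing $1$. Denote the corresponding word length by $|\cdot|$. For $g\in\Gamma$, we now write $\pi(g)$ and $g|_x\in\Gamma$ for the data of $\psi(g)$. By Lemma \ref{sections}, $s|_x\in S$ for all $s\in S$.

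\begin{lemma}\label{contraction}
Let $g=s_n\cdots s_1$ with $s_i\in S$, and let $x\in X$. Set $z_0=x$ and $z_i=\pi(s_i)z_{i-1}$, so that
\begin{equation}\label{section word}
g|_x=s_n|_{z_{n-1}}\cdots s_2|_{z_1}\,s_1|_{z_0}.
\end{equation}
Then the product of any $b$ or fewer consecutive factors of (\ref{section word}) lies in $S$. In particular, the section $g|_x$ has length at most $\lceil n/b\rceil$.
\end{lemma}

\begin{proof}
Consider the factors $s_{i+p}|_{z_{i+p-1}}$ for $1\leq p\leq b$. By Lemma \ref{sections}, $d(z_i,z_{i+p-1})\leq2(p-1)$. By the same lemma, the $p$-th factor is then a word in contents occurring within distance $2p\leq2b$ of $z_i$. Lemma \ref{local}(b) provides one packet $\rho$ containing all of these contents, so the factors all lie in $\Gamma_\rho\subseteq S$.
\end{proof}

Recall that $b=30\kappa$, and let $e$ be the constant of Lemma \ref{kernel}.

\begin{lemma}\label{periodic}
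If $|g|\leq\kappa^j$ for an integer $j\geq0$, then the order of $g$ divides $900\,(30e)^j$. In particular, $\Gamma$ is periodic.
\end{lemma}

\begin{proof}
We induct on $j$. If $j=0$, then $g\in S$, and the statement follows from Lemma \ref{finite}.

Let $j\geq1$ and set $o=900\,(30e)^{j-1}$. As $T$ has exponent $30$, we have $\pi(g^{30})=1$. By Lemma \ref{contraction}, every section of $g^{30}$ has length at most $30\kappa^j/b=\kappa^{j-1}$. By the inductive hypothesis, each of these sections has order dividing $o$. Hence $\psi(g^{30o})=1$, that is, $g^{30o}\in Z$. Thus $g^{30oe}=1$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{orders}}

Fix a finite presentation of $\Gamma$ with generating set $S$, and let $\delta$ be its Dehn function. In this section, constants depend on $\Gamma$ and on this presentation, but not on $n$.

\begin{lemma}\label{recursion}
There is a constant $C\geq1$ such that for all $n\geq1$,
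$$\delta(n)\leq C\,\delta(\lceil n/b\rceil)+Cn^2.$$
\end{lemma}

\begin{proof}
The group $\Gamma\wr T$ has a finite presentation whose generators are the elements $t\in T$ and $[s]_x$, for $s\in S$ and $x\in X$. Its relations are:

\begin{enumerate}
\item[(i)] the multiplication table of $T$;
\item[(ii)] $t[s]_xt^{-1}=[s]_{tx}$;
\item[(iii)] $[s]_x[s']_y=[s']_y[s]_x$ for $x\neq y$;
\item[(iv)] for each $x$, a copy of the defining relations of $\Gamma$ in the generators $[s]_x$.
\end{enumerate}

For $s\in S$, the word $w_s=\pi(s)\prod_x[s|_x]_x$ represents $\psi(s)$.

Let $w$ be a word of length at most $n$ representing $1$ in $\Gamma$. Since $S$ is symmetric and contains $1$, at a cost of $O(n)$ relations we may assume that $w=s_n\cdots s_1$ with $s_i\in S$. The word $w'=w_{s_n}\cdots w_{s_1}$ has length $(|X|+1)n$. We estimate its area in three steps.

\textbf{1.} Use (ii) to move all generators from $T$ to the left. Their product is $\pi(w)=1$, so they can be removed by (i). Then use (iii) to sort the remaining generators according to their subscripts. This takes $O(n^2)$ relations. The result is $\prod_x[v_x]_x$, where $v_x$ is the word of length $n$ on the right side of (\ref{section word}). Each $v_x$ represents $1$ in $\Gamma$, since $\psi(w)=1$.

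\textbf{2.} Cut each $v_x$ into $\lceil n/b\rceil$ subwords of length at most $b$. By Lemma \ref{contraction}, each subword is equal in $\Gamma$ to a single element of $S$. Only finitely many equalities of this kind exist, so each has bounded area. Hence $O(n)$ relations of type (iv) replace every $v_x$ with a word of length $\lceil n/b\rceil$.

\textbf{3.} Each of the resulting $|X|$ words represents $1$ in $\Gamma$. So it can be removed using at most $\delta(\lceil n/b\rceil)$ relations of type (iv).

Thus
$$\Area_{\Gamma\wr T}(w')\leq|X|\,\delta(\lceil n/b\rceil)+O(n^2).$$
By Lemma \ref{kernel}, $\psi$ is an epimorphism with finite kernel. The statement now follows from Lemma \ref{finite kernel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $\Gamma$ is finitely presented by Section 4.1, infinite by Corollary \ref{infinite}, and periodic by Lemma \ref{periodic}.

Lemma \ref{recursion} gives $\delta(b^j)\leq C\delta(b^{j-1})+Cb^{2j}$ for all $j\geq1$. Set $\mu=2Cb^2$ and $C'=\max(\delta(1),1)$. If $\delta(b^{j-1})\leq C'\mu^{j-1}$, then
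$$\delta(b^j)\leq CC'\mu^{j-1}+Cb^2\mu^{j-1}\leq C'\mu^j.$$
So $\delta(b^j)\leq C'\mu^j$ for all $j\geq0$. Taking $j=\lceil\log_bn\rceil$, we conclude that
$$\delta(n)\leq C'\mu\,n^{\log_b\mu}$$
for all $n\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orders}]
The constant $e$ does not depend on $\kappa$, so we may choose $\kappa$ with $\log_\kappa(30e)\leq\varepsilon$. Suppose $|g|\leq n$, and apply Lemma \ref{periodic} with $j=\lceil\log_\kappa n\rceil$. This shows that the order of $g$ is at most
$$900\,(30e)^{1+\log_\kappa n}\leq 27000\,e\,n^\varepsilon.$$
Passing to another finite generating set changes only the constant factor.
\end{proof}

\section{Proof of Corollary \ref{fiber}}

Let $\langle S\mid\mathcal{R}\rangle$ be the presentation of $\Gamma$ fixed in Section 6, and let $L$ be the free group with basis $S$. Set
$$H=\{(u,v)\in L\times L:\ u=v\text{ in }\Gamma\}.$$
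The cosets of $H$ correspond to the elements of $\Gamma$, so $H$ has infinite index. Given $(u,v)\in L\times L$, choose a positive common multiple $p$ of the orders of $u$ and $v$ in $\Gamma$. Then $(u,v)^p\in H$.

Now let $(u,v)\in H$, where the lengths of $u$ and $v$ sum to at most $n$, and let $C$ be the largest length of a word in $\mathcal{R}$. A van Kampen diagram of minimal area for $uv^{-1}$ has at most $n+C\delta(n)$ edges. So it expresses $uv^{-1}$ as a product of at most $\delta(n)$ elements $fr^{\pm1}f^{-1}$, with $r\in\mathcal{R}$ and $f$ of length at most $n+C\delta(n)$.

We have $(u,v)=(uv^{-1},1)(v,v)$ and $(frf^{-1},1)=(f,f)(r,1)(f,f)^{-1}$. Hence $H$ is generated by the finitely many elements $(s,s)$ and $(r,1)$, and the length of $(u,v)$ with respect to these generators is at most
$$\delta(n)\big(2n+2C\delta(n)+1\big)+n.$$
This is bounded by a polynomial in $n$, by Theorem \ref{main}. \qed

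\section{References}

[1] J.-C. Birget, A. Yu. Ol'shanskii, E. Rips, M. V. Sapir, \textit{Isoperimetric functions of groups and computational complexity of the word problem}, Ann. of Math. 156 (2002), 467--518.

[2] B. Chornomaz, F. Wagner, \textit{Quasilinear emulation of Turing machines by $S$-machines}, arXiv:2304.07603 (2023).

[3] E. Ghys, P. de la Harpe (eds.), \textit{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser (1990).

[4] E. S. Golod, \textit{On nil-algebras and finitely approximable $p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 273--276.

[5] R. I. Grigorchuk, \textit{On Burnside's problem on periodic groups}, Funktsional. Anal. i Prilozhen. 14 (1980), 53--54.

[6] M. Gromov, \textit{Hyperbolic groups}, in: Essays in Group Theory, MSRI Publ. 8, Springer (1987), 75--263.

[7] S. Krsti\'c, J. McCool, \textit{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141 (1999), 175--183.

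[8] R. C. Lyndon, P. E. Schupp, \textit{Combinatorial Group Theory}, Springer (1977).

[9] P. Moravec, \textit{Schur multipliers and power endomorphisms of groups}, J. Algebra 308 (2007), 12--25.

[10] V. Nekrashevych, \textit{Self-Similar Groups}, Math. Surveys Monogr. 117, Amer. Math. Soc. (2005).

[11] P. M. Neumann, \textit{Some questions of Edjvet and Pride about infinite groups}, Illinois J. Math. 30 (1986), 301--316.

[12] P. S. Novikov, S. I. Adian, \textit{Infinite periodic groups I, II, III}, Izv. Akad. Nauk SSSR Ser. Mat. 32 (1968).

[13] A. Yu. Ol'shanskii, \textit{Hyperbolicity of groups with subquadratic isoperimetric inequality}, Internat. J. Algebra Comput. 1 (1991), 281--289.

[14] A. Yu. Ol'shanskii, M. V. Sapir, \textit{Embeddings of relatively free groups into finitely presented groups}, Contemp. Math. 264 (2000), 23--47.

[15] A. Yu. Ol'shanskii, M. V. Sapir, \textit{Non-amenable finitely presented torsion-by-cyclic groups}, Publ. Math. IH\'ES 96 (2003), 43--169.

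[16] OpenAI, \textit{An infinite finitely presented periodic group}, preprint, github.com/openai/math (September 2026).

[17] OpenAI, \textit{An infinite finitely presented residually finite $2$-group}, preprint, github.com/openai/math (October 2026).

[18] D. J. S. Robinson, \textit{A Course in the Theory of Groups}, 2nd ed., Springer (1996).

[19] F. Wagner, \textit{Torsion subgroups of groups with quadratic Dehn function}, arXiv:2010.05381 (2020).

[20] F. Wagner, \textit{Quasi-isometric Higman embeddings and the Dehn function}, arXiv:2509.17841 (2025).

\end{document}
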